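\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}

\newcommand{\Id}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ie}{\mathcal{I}_e}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\title{The invariant measures of the exclusion process\\ with a slow bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study the asymmetric simple exclusion process on $\Z$ with jump rates changed on finitely many bonds. Whenever this defect lowers the maximal current, we determine all extremal invariant measures. For the totally asymmetric process with a slow bond of any strength this answers a question of Liggett: apart from the blocking configurations, the measures constructed by Basu, Sarkar and Sly are the only ones. In particular, the defect cannot hold a shock in place, and no invariant measure has the critical density on both sides. The proof describes second class particles through the crossing of two height functions. It needs no last passage representation and therefore also covers partial asymmetry.
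\end{abstract}

\section{Introduction}
In the asymmetric simple exclusion process (ASEP), particles hop between neighboring sites of $\Z$ and each site holds at most one of them. We write $\eta(x)\in\{0,1\}$ for the number of particles at $x$ and call \emph{bond $x$} the pair of sites $(x-1,x)$. If the target site is vacant, a particle crosses bond $x$ to the right at rate $p_x>0$ and to the left at rate $q_x\geq 0$.

On cylinder functions the generator is
\begin{equation}
LF(\eta)=\sum_{x\in\Z}\big[p_x\eta(x-1)(1-\eta(x))+q_x\eta(x)(1-\eta(x-1))\big]\big(F(\eta^{x-1,x})-F(\eta)\big),
\end{equation}
where $\eta^{x-1,x}$ is $\eta$ with the two sites of bond $x$ exchanged, see~\cite{Li85}. We assume that $(p_x,q_x)=(p,q)$ for $|x|>b$, where $p>q\geq0$, and we scale time so that $p-q=1$. The bonds $|x|\leq b$ form the \emph{defect}. The basic example is the totally asymmetric process (TASEP) with a slow bond: $q_x=0$ for all $x$, $p_0=r<1$, and $p_x=1$ otherwise.

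Without a defect, the invariant measures were classified by Liggett~\cite{Li76}. The extremal ones are the Bernoulli product measures $\nu_\rho$, which carry the flux
\begin{equation}
f(\rho)=\rho(1-\rho),
\end{equation}
and a sequence of blocking measures $\pi_n$ with zero flux. The finite-range case was studied in~\cite{BLM02}. Both works rely on the translation invariance of the rates. For inhomogeneous rates, criteria for the existence of non-reversible invariant measures are given in~\cite{CL07}.

The slow bond was introduced by Janowsky and Lebowitz~\cite{JL92,JL94}. On the hydrodynamic scale a defect acts through a single number, the maximal current $J$ which it lets pass~\cite{Se01,Ba04}. Let $\lambda\leq 1/2$ solve $f(\lambda)=J$. For TASEP with a slow bond, Basu, Sidoravicius and Sly~\cite{BSS14} proved that $J<1/4$ for every $r<1$. Basu, Sarkar and Sly~\cite{BSS17} then constructed the invariant measures predicted in~\cite[p.~307]{Li99}. There is one with density $\rho$ on both sides for each $\rho<\lambda$ and each $\rho>1-\lambda$, and one with density $1-\lambda$ far to the left and $\lambda$ far to the right. They also record two further questions of Liggett. Are these the only non-trivial extremal invariant measures? Does a similar picture hold for ASEP, where last passage percolation is not available? To our knowledge both questions have remained open.

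We answer the first question for every $r<1$, and the second whenever $J<1/4$. Let $\Ie$ be the set of extremal invariant measures. We prove in Theorem~\ref{thmMain} that, for any defect with $J<1/4$,
\begin{equation}\label{eqList}
\Ie=\big\{\mu_\rho:\rho\in[0,\lambda)\cup(1-\lambda,1]\big\}\cup\{\mu_*\}\cup\{\pi_n:n\in\Z\}.
\end{equation}
Here $\mu_\rho$ approaches $\nu_\rho$ at both ends of the lattice, $\mu_*$ approaches $\nu_{1-\lambda}$ at $-\infty$ and $\nu_\lambda$ at $+\infty$, and the $\pi_n$ are explicit blocking measures. If $J=1/4$, we still find all elements of $\Ie$ with flux below $1/4$. Three features of \eqref{eqList} cannot be seen from hydrodynamics: each measure in the list is the only one with its flux and densities (blocking measures aside), the densities $(\lambda,\lambda)$ do not occur, and neither do the shocks $(\rho,1-\rho)$ with $0<\rho<1/2$.

Our starting point is an idea of Ferrari and Nejjar~\cite{FN23}. They cut the initial condition of TASEP into a left and a right part, evolve the two parts separately, and locate the second class particle where the two height functions cross. We use a version of this for ASEP in two ways. First, it shows that a second class particle in a region of low density can escape to $+\infty$, which gives uniqueness. Second, it allows us to attach to an invariant measure with low density on the left a stationary process \emph{without} defect, which agrees with it far to the left. An invariant shock would give two such processes whose crossing point stays tight. This contradicts Liggett's theorem.

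Some of the ingredients have a history. Labelling second class particles and comparing the labels with a blocking measure goes back to~\cite{FKS91}, see also~\cite{BS10}. Related bounds are used to localize discrepancies in~\cite{ACH24}. Counting discrepancies in invariant couplings is the method of~\cite{Li76}. For the KPZ equation without defect, stationary shocks were excluded in~\cite{DS24} through the fluctuations of the difference of two solutions.

Section~\ref{SectFinite} sets up the model and proves the finite-time statement on two height functions, Theorem~\ref{thmCross}. Section~\ref{SectClass} contains Theorem~\ref{thmMain} and its proof. In Appendix~\ref{AppHydro} we derive the form of the hydrodynamic limit that we need.

\section{The crossing of two height functions}\label{SectFinite}
We first fix the graphical construction and collect standard facts. Then we compare the solution started from the minimum of two height functions with the minimum of the two solutions.

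\subsection{The model}\label{SectModel}
Bond $x$ carries independent Poisson processes on $\R$ of \emph{right marks}, with rate $p_x$, and \emph{left marks}, with rate $q_x$. At a mark, a particle crosses the bond in the indicated direction if it can. This is the \emph{perturbed} dynamics. The \emph{homogeneous} dynamics uses the same marks on the bonds $|x|>b$ and independent marks with rates $p,q$ on the defect. A process driven by the marks from some time on is called a perturbed or homogeneous \emph{solution}.

A solution $\eta$ has a height function $h$ with
\begin{equation}
h(x+1,t)-h(x,t)=1-2\eta_t(x),\qquad h(x,t)-x\in2\Z.
\end{equation}
A right mark on bond $x$ replaces $h(x)$ by $\min\{h(x-1),h(x+1)\}+1$. A left mark replaces it by $\max\{h(x-1),h(x+1)\}-1$. Thus $h(x,t)-h(x,s)$ is twice the net number of particles that crossed bond $x$ during $(s,t]$. A site where two configurations differ is a \emph{discrepancy}. If $\eta\leq\xi$, the discrepancies are the second class particles. We use the following standard properties.
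\begin{itemize}
\item[(P1)] \emph{Monotonicity.} For two solutions driven by the same marks, the relations $\eta\leq\eta'$ and $h\leq h'+c$ are preserved in time.
\item[(P2)] \emph{Finite speed.} There is $V\geq2$ such that each of the following holds during a given time interval of length $n\geq1$, except with probability $Ce^{-cn}$. Solutions which initially agree on a given interval $[a,a']$, possibly infinite, and use the same marks there, keep agreeing on $[a+Vn,a'-Vn]$. No discrepancy traverses a given interval of length $Vn$. A given bond carries at most $Vn$ marks.
\item[(P3)] \emph{Passive marks.} Consider one or several solutions of the same dynamics. A mark is passive if, in each of them, the two sites of its bond are in the same state. Given the trajectories, the passive marks are still Poisson with their original rates.
\item[(P4)] \emph{Reflection.} The map $h(x)\mapsto h(-x)$ turns a solution into a solution for the reflected defect. It exchanges left with right and particles with holes.
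\end{itemize}
For a solution $h$, a time $s$ and an interval $I\subset\Z$, let $h_{I,s}$ be the solution of the same dynamics which starts at time $s$ from
\begin{equation}\label{eqTrunc}
\min_{y\in I}\{h(y,s)+|x-y|\},\qquad x\in\Z.
\end{equation}
In words, we fill the sites to the left of $I$ and empty those to the right. By (P1), $h_{I,s}\geq h$. We write $h_I=h_{I,0}$.

An invariant measure $\mu$ has a flux
\begin{equation}
\phi(\mu)=\E_\mu\big[p_x\eta(x-1)(1-\eta(x))-q_x\eta(x)(1-\eta(x-1))\big],
\end{equation}
which does not depend on $x$. Let $h^{\rm step}$ be the perturbed solution started from $|x|$. By (P1), $\E\, h^{\rm step}(0,t)$ is subadditive in $t$, and $h(0,t)-h(0,0)\leq h^{\rm step}(0,t)$ for every perturbed solution $h$. Hence
\begin{equation}\label{eqJ}
J=\lim_{t\to\infty}\frac{\E\, h^{\rm step}(0,t)}{2t}\quad\text{exists, and}\quad \phi(\mu)\leq J\text{ for every invariant }\mu.
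\end{equation}

We also recall some general facts~\cite{Li85,Li99}. Every \emph{Ces\`aro limit}, meaning a limit point of $t^{-1}\int_0^t{\rm Law}(\eta_s)\,ds$, is invariant. An invariant measure gives a stationary solution, defined for $t\in\R$, such that the marks after any time are independent of the past. This solution is ergodic if and only if the measure is extremal, and every invariant measure is a mixture of extremal ones. The same holds for several coupled solutions. In particular, any two invariant measures, each for either dynamics, have an invariant coupling. It can be chosen extremal if both measures are extremal, and the marginals of an extremal coupling are extremal.

Next we define the blocking measures. Let $\Omega_n$ be the set of configurations obtained from $\Id_{x\geq n}$ by finitely many jumps. For $\eta\in\Omega_n$, let $m_x(\eta)\geq0$ be the net number of leftward crossings of bond $x$ needed to produce $\eta$, and let $|\eta|=\sum_xm_x(\eta)$. Set
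\begin{equation}
\pi_n(\eta)=Z_n^{-1}\prod_{x\in\Z}(q_x/p_x)^{m_x(\eta)},\qquad \eta\in\Omega_n,
\end{equation}
with $0^0=1$. The numbers $m_x(\eta)$ are the lengths of the diagonals of a Young diagram with $|\eta|$ boxes. Therefore $m_x(\eta)\leq|\eta|^{1/2}$, the bonds with $m_x(\eta)>0$ form an interval containing $n$ unless $|\eta|=0$, and at most $e^{C\sqrt m}$ configurations have $|\eta|=m$. Since $q/p<1$ and $Z_n\geq1$, we get $Z_n<\infty$ and
\begin{equation}\label{eqBlock}
\pi_n(|\eta|\geq m)\leq Ce^{-cm}\quad\text{uniformly in }n.
\end{equation}
The measure $\pi_n$ satisfies detailed balance on every bond. It is the only invariant measure on $\Omega_n$, because $\Id_{x\geq n}$ can be reached from every state of $\Omega_n$. Hence it is extremal. For TASEP it is the point mass at $\Id_{x\geq n}$.

\begin{thm}[Liggett~\cite{Li76}]\label{thmLiggett}
The extremal invariant measures of the homogeneous dynamics are the $\nu_\rho$, $\rho\in[0,1]$, and its blocking measures $\pi_n$, $n\in\Z$.
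\end{thm}

\subsection{The minimum of two solutions}
For TASEP the evolution commutes with taking the minimum of two height functions, and this underlies~\cite{FN23}. For $q>0$ there is an error, but it is tight and confined to the region where the two functions cross.

\begin{thm}\label{thmCross}
Let $h^-,h^+$ be homogeneous solutions with deterministic initial data such that $\eta_0^-\leq\eta_0^+$ and $h^-(y,0)=h^+(y,0)$ for some $y$. Let $h$ be the homogeneous solution started from $\min\{h^-,h^+\}$. For every $t\geq0$ there is a random variable $G_t\geq0$ such that, for all $x\in\Z$,
\begin{equation}\label{eqCross}
0\leq\min\{h^-(x,t),h^+(x,t)\}-h(x,t)\leq2G_t\,\Id_{|h^-(x,t)-h^+(x,t)|<2G_t},
\end{equation}
and $\Pb(G_t\geq m)\leq Ce^{-cm}$. The constants $C,c>0$ depend only on $q$.
\end{thm}
\begin{proof}
The function $d(x,t)=\frac12(h^-(x,t)-h^+(x,t))$ increases by one across each discrepancy of $(\eta^-_t,\eta^+_t)$ and is constant elsewhere. Give the discrepancy at site $x$ the label $d(x+1,t)$. The labels are ordered, and a discrepancy keeps its label when it moves. We have $\eta^-_t\leq\eta_t\leq\eta^+_t$. Let $\sigma_t(i)$ be the value of $\eta_t$ at the discrepancy with label $i$, and put $\sigma_t(i)=\Id_{i\geq1}$ if $i$ is not a label. Then $\sigma_0(i)=\Id_{i\geq1}$ for all $i$.

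A mark on a bond containing at most one discrepancy does not change $\sigma$. A mark on a bond joining two discrepancies is passive for $(\eta^-,\eta^+)$, and it acts on $\sigma$ as a mark of the same direction on the bond joining the two labels. By (P3), given the trajectory of $(\eta^-,\eta^+)$, the process $\sigma$ is a homogeneous ASEP in which each bond is switched off during a prescribed set of times. In particular $\sigma_t\in\Omega_1$.

Next,
\begin{equation}
h^-(x,t)-h(x,t)=2\sum_{i\leq d(x,t)}\sigma_t(i).
\end{equation}
Indeed, this holds at $t=0$, and both sides change by twice the net number of particles of $\eta-\eta^-$ that cross bond $x$ to the left. Since $m_{d+1}(\sigma)=\sum_{i\leq d}\sigma(i)-\max\{d,0\}$, we obtain the identity
\begin{equation}
\min\{h^-(x,t),h^+(x,t)\}-h(x,t)=2\,m_{d(x,t)+1}(\sigma_t).
\end{equation}
Put $G_t=|\sigma_t|$. Then $m_{d+1}(\sigma_t)\leq G_t$, and $m_{d+1}(\sigma_t)>0$ implies $G_t>|d|$. This gives \eqref{eqCross}.

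Finally, let $\sigma'$ be driven by the same marks as $\sigma$, but started from the homogeneous blocking measure $\pi_1$. Detailed balance holds on each bond separately, so $\sigma'_t$ has law $\pi_1$. The inequalities $m_i(\sigma_t)\leq m_i(\sigma'_t)$, $i\in\Z$, hold at $t=0$. They express an ordering of height functions and are therefore preserved. So the tail bound follows from \eqref{eqBlock}.
\end{proof}

For $a\leq y\leq a'$, with $a$ and $a'$ possibly infinite, the theorem applies to $h^-=h_{[a,y]}$ and $h^+=h_{[y,a']}$. Their minimum at time $0$ is $h_{[a,a']}$.

\section{Classification of the invariant measures}\label{SectClass}
\subsection{Main results}
We say that a measure has \emph{densities} $(\rho_-,\rho_+)$ if $n^{-1}\sum_{x=1}^n\eta(\pm x)\to\rho_\pm$ almost surely. We write $\tau_x\mu$ for the law of $\eta(x+\cdot)$ under $\mu$. As before, $\Ie$ refers to the perturbed dynamics.

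\begin{thm}\label{thmMain}
We have $0<J\leq1/4$. Let $\lambda\leq1/2$ solve $f(\lambda)=J$.
\begin{itemize}
\item[(a)] Every $\mu\in\Ie$ has densities $(\rho_-,\rho_+)$ with $f(\rho_\pm)=\phi(\mu)\leq J$, and $\tau_x\mu\to\nu_{\rho_\pm}$ weakly as $x\to\pm\infty$.
\item[(b)] For each $\rho\in[0,\lambda)\cup(1-\lambda,1]$, exactly one $\mu_\rho\in\Ie$ has densities $(\rho,\rho)$. It is the only Ces\`aro limit of the process started from $\nu_\rho$. The $\mu_\rho$ and the $\pi_n$ are all the elements of $\Ie$ with flux less than $J$.
\item[(c)] If $J<1/4$, exactly one $\mu_*\in\Ie$ has flux $J$. Its densities are $(1-\lambda,\lambda)$. It is the only Ces\`aro limit of the process started from the step initial condition $\Id_{x<0}$, or from $\nu_\rho$ with $\lambda\leq\rho\leq1-\lambda$.
\end{itemize}
In particular, \eqref{eqList} holds whenever $J<1/4$.
\end{thm}

The condition $J<1/4$ can be checked in the following cases.

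\begin{cor}\label{corMain}
The list \eqref{eqList} is complete
\begin{itemize}
\item[(i)] for TASEP with finitely many slow bonds of arbitrary strength, that is, if $q_x=0$ and $p_x\leq1$ for all $x$, with $p_x<1$ for some $x$;
\item[(ii)] for ASEP with any defect such that $\min_xp_x<1/4$.
\end{itemize}
In both cases no invariant measure approaches $\nu_\lambda$ at $-\infty$ or $\nu_{1-\lambda}$ at $+\infty$. For TASEP with one slow bond, $\mu_\rho$ and $\mu_*$ are the measures constructed in~\cite{BSS17}.
\end{cor}

\begin{remark}
Two questions are not settled here. We do not decide for which other defects $J<1/4$. If $J=1/4$, we do not prove that there is only one extremal invariant measure with flux $1/4$.
\end{remark}

The proof of Theorem~\ref{thmMain} begins with a localization lemma, a shape theorem and a balance equation for discrepancies. These prepare the two main steps, Propositions~\ref{propEscape} and~\ref{propNoShock}. We call events indexed by $n$ \emph{negligible} if their probability is $O(n^{-m})$ for every $m$, uniformly in the initial data under consideration.

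\subsection{Localization}
Set
\begin{equation}
g(z,u)=\begin{cases}\dfrac{u^2+z^2}{2u},&|z|\leq u,\\[1ex] |z|,&|z|>u,\end{cases}
\qquad
\mathcal T_uk(x)=\min_{y\in\Z}\{k(y,0)+g(x-y,u)\}.
\end{equation}
Height functions are $1$-Lipschitz, so the minimum is attained with $|x-y|\leq u+1$. By Proposition~\ref{propHydro}, a homogeneous solution $k$ satisfies $|k(x,n)-\mathcal T_nk(x)|\leq\e n$ outside a negligible event. Characteristics in a region of slope $\alpha$ have speed $\alpha$. The next lemma turns this macroscopic fact into an exact statement.

\begin{lem}\label{lemLoc}
Let $0<\alpha<1$ and $\e=\alpha^2/40$. Let $k$ be a homogeneous solution with deterministic initial data such that
\begin{equation}\label{eqLocHyp}
\begin{aligned}
k(y,0)-k(0,0)&\leq\alpha y+\e n,&&-n\leq y\leq0,\\
k(y,0)-k(0,0)&\geq\alpha y-\e n,&&0\leq y\leq2n.
\end{aligned}
\end{equation}
Then, outside a negligible event, $k(x,n)=k_{(-\infty,0]}(x,n)$ for all $x\leq\alpha n/2$.
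\end{lem}
\begin{proof}
Let $k(0,0)=0$, $k^-=k_{(-\infty,0]}$, $k^+=k_{[0,\infty)}$, $x_0=\lfloor\alpha n/2\rfloor$ and $\ell=\alpha x_0+\frac12(1-\alpha^2)n$. For $|z|\leq n$ we have
\begin{equation}\label{eqSquare}
g(z,n)=\alpha z+\frac{1-\alpha^2}{2}\,n+\frac{(z-\alpha n)^2}{2n}.
\end{equation}
The choice $y=-x_0$ gives $\mathcal T_nk^-(x_0)\leq\ell+\e n+O(1)$. In $\mathcal T_nk^+(x_0)$ we may restrict to $0\leq y\leq x_0+n+1$. For these $y$ we have $x_0-y-\alpha n\leq-\alpha n/2$. So \eqref{eqLocHyp} and \eqref{eqSquare} give
\begin{equation}
\mathcal T_nk^+(x_0)\geq\ell+\alpha^2n/8-\e n-O(1)=\ell+4\e n-O(1).
\end{equation}
By Proposition~\ref{propHydro}, $k^+(x_0,n)-k^-(x_0,n)\geq\e n/2$ outside a negligible event. The difference $k^+-k^-$ is nonincreasing in $x$, so the same bound holds for all $x\leq x_0$. The claim now follows from Theorem~\ref{thmCross}.
\end{proof}

\subsection{Macroscopic shape}
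\begin{prop}\label{propShape}
Let $\mu\in\Ie$ have flux $\phi$, and let $h$ be the height function of the stationary solution, with $h(0,0)=0$. Then $0\leq\phi\leq1/4$. With $\alpha=\sqrt{1-4\phi}$, there are constants $\alpha_\pm\in\{-\alpha,\alpha\}$ such that almost surely
\begin{equation}\label{eqShape}
\sup_{0\leq\pm x\leq n,\ |t|\leq n}|h(x,t)-2\phi t-\alpha_\pm x|=o(n).
\end{equation}
In particular, $\mu$ has densities $\rho_\pm=(1-\alpha_\pm)/2$, and $f(\rho_\pm)=\phi$.
\end{prop}
\begin{proof}
By (P4) it is enough to consider $x\geq0$.

\emph{Step 1: limit points.} Let $U_n(x,t)=h(\lfloor nx\rfloor,nt)/n$. By the bound on the number of marks in (P2) and Borel--Cantelli, almost surely every subsequence of $(U_n)$ has a further subsequence converging locally uniformly. Each limit $U$ is Lipschitz, with constant $1$ in $x$. By the ergodic theorem, $U(0,t)=2\phi t$.

Fix $\delta,\e>0$ and consider integers $x,s,u$ with $x,|s|,u\leq n/\delta$, $u\geq\delta n$ and $x\geq2Vu$. By (P2), outside a negligible event, $h(x,s+u)$ equals the value of the homogeneous solution started from $h(\cdot,s)$. We apply Proposition~\ref{propHydro} conditionally on $h(\cdot,s)$, take a union bound and use Borel--Cantelli. Letting $\delta,\e\to0$ along a sequence, we find that almost surely every limit point satisfies
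\begin{equation}\label{eqHL}
U(x,t)=\min_{|w|\leq1}\Big\{U(x-wu,t-u)+u\,\frac{1+w^2}{2}\Big\},\qquad x>0,\quad0<u\leq\frac{x}{2V}.
\end{equation}

\emph{Step 2: solutions of \eqref{eqHL}.} From \eqref{eqHL} and the Lipschitz bound we get $0\leq U(x,t)-U(x,t-u)\leq u/2$. By continuity at $x=0$, this gives $0\leq\phi\leq1/4$. Put $W=U-2\phi t$. Along any segment in $\{x\geq0\}$ with duration $u$ and velocity $w$,
\begin{equation}\label{eqSub}
W(\text{end})-W(\text{start})\leq u\,(w^2+\alpha^2)/2.
\end{equation}
For $|w|\leq1$ this follows by subdividing the segment. For $|w|>1$ we use velocity $\pm1$, the Lipschitz bound in $x$, and $|w|\leq(1+w^2)/2$. Applying \eqref{eqSub} to segments between $(x,t)$ and the boundary, and optimizing over $w$, gives $|W(x,t)|\leq\alpha x$. This completes the proof if $\alpha=0$, so let $\alpha>0$.

Start from a point $(x,t)$ with $x>0$ and repeatedly follow a minimizer in \eqref{eqHL}, each time with the largest allowed $u$. This gives a backward polygonal path with equality in \eqref{eqSub} on each piece. By strict convexity and \eqref{eqSub}, the path is a straight line, say with velocity $w$. There are two cases.

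If the line reaches the boundary, then $W(x,t)=x(w^2+\alpha^2)/(2w)\geq\alpha x$. Hence $W(x,t)=\alpha x$.

Otherwise the line is defined for all earlier times, and for every $u>0$,
\begin{equation}
W(x,t)=W(x-wu,t-u)+u\,\frac{w^2+\alpha^2}{2}\geq-\alpha x+u\,\frac{(w+\alpha)^2}{2}.
\end{equation}
Hence $w=-\alpha$, and $W+\alpha x$ has a constant value $c\geq0$ on the line. Let $(x',t')$ be any point of the half-plane. By \eqref{eqSub}, the function $W+\alpha x$ increases by at most $O(1/u)$ along the segment from $(x+\alpha u,t-u)$ to $(x',t')$. Letting $u\to\infty$ gives $W(x',t')+\alpha x'\leq c$. In particular, $c$ is the same for all points of this second kind.

Altogether, for some $c\in[0,\infty]$,
\begin{equation}\label{eqTent}
W(x,t)=\min\{\alpha x,\ c-\alpha x\}.
\end{equation}

\emph{Step 3: convergence.} Let $a(n)=h(n,0)/n$, so that $|a(n+1)-a(n)|\leq2/n$. Suppose that $\liminf a<\beta<\beta'<\limsup a$. Then $|\beta|<\alpha$. There are $n_l<n'_l$ with $n_l\to\infty$ such that $a(n_l)\leq\beta$, $a(n'_l)\geq\beta'$ and $a>\beta$ on $(n_l,n'_l]$. We have $a(n_l)\to\beta$, and $n'_l/n_l\geq x_0$ for some $x_0>1$ and all large $l$. A limit point along $(n_l)$ therefore satisfies $W(1,0)=\beta$ and $W(x_0,0)\geq\beta x_0$. This contradicts \eqref{eqTent}.

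So $a(n)$ converges to some $\alpha_+$, and every limit point has $W(x,0)=\alpha_+x$. By \eqref{eqTent}, $\alpha_+\in\{-\alpha,\alpha\}$ and $W(x,t)=\alpha_+x$ for all $t$. The limit $\alpha_+$ is conserved by the dynamics, so it is deterministic by ergodicity.
\end{proof}

\subsection{The flux of discrepancies}
Let $(\eta,\xi)$ be a stationary pair of solutions, each of them perturbed or homogeneous. A discrepancy is \emph{positive} if $\eta(x)>\xi(x)$ and \emph{negative} otherwise. On a bond where the two solutions use the same marks, no discrepancy is created, and any mark annihilates two opposite discrepancies occupying that bond. For such a bond $x$, let $j_x$ be the mean net rate at which positive discrepancies cross it to the right without being annihilated. This is the expectation of a bounded cylinder function. If the bonds $x$ and $x+1$ are both of this kind, stationarity gives
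\begin{equation}\label{eqBalance}
j_x-j_{x+1}=a_x\geq0,
\end{equation}
where $a_x$ is the mean rate at which a positive discrepancy at site $x$ is annihilated. Hence the limits $j_{\pm\infty}$ exist, and $a_x\to0$ as $|x|\to\infty$.

We need two standard observations for solutions of the same dynamics~\cite{Li76}. First, if $a_x=0$ for all $x$, then the pair is \emph{ordered}: almost surely $\eta\leq\xi$ or $\eta\geq\xi$. Indeed, two consecutive discrepancies of opposite sign can be made adjacent by finitely many right marks, and this would force $a_x>0$ for some $x$. Second, the events $\{\eta\leq\xi\}$ and $\{\eta\geq\xi\}$ are invariant. On the first there are no positive discrepancies, and on the second their current is the difference of the two currents. Thus an ordered invariant coupling of $\nu_a$ and $\nu_c$ for the homogeneous dynamics has
\begin{equation}\label{eqjBern}
j_x=(f(a)-f(c))\Id_{a>c}.
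\end{equation}

By Proposition~\ref{propShape} and ergodic decomposition, the densities $\rho_\pm(\eta)$ exist almost surely under every invariant measure.

\begin{lem}\label{lemFlux}
For every stationary pair,
\begin{equation}\label{eqFlux}
j_{\pm\infty}=\E\Big[\big(f(\rho_\pm(\eta))-f(\rho_\pm(\xi))\big)\Id_{\rho_\pm(\eta)>\rho_\pm(\xi)}\Big].
\end{equation}
If both solutions follow the same dynamics, then $j_{-\infty}\geq j_{+\infty}$. If in addition their laws are extremal and have the same flux, then the pair is ordered.
\end{lem}
\begin{proof}
By ergodic decomposition we may assume that both marginals are extremal. Take a limit point of the averages of the shifts of the joint law by $1,\ldots,n$. It is translation invariant and invariant for the homogeneous coupled dynamics. It is ordered because $a_x\to0$.

By Theorem~\ref{thmLiggett}, its first marginal is a mixture $\int\nu_a\,m(da)$. The mean density is $\int a\,m(da)=\rho_+(\eta)$. The flux is $\int f(a)\,m(da)$, and it equals the flux of $\eta$, which is $f(\rho_+(\eta))$. Since $f$ is strictly concave, $m$ is the point mass at $\rho_+(\eta)$. The same applies to the second marginal. Now \eqref{eqjBern} gives \eqref{eqFlux} at $+\infty$, and the argument at $-\infty$ is the same.

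If the two dynamics coincide, \eqref{eqBalance} holds for all $x$, so $j_{-\infty}-j_{+\infty}=\sum_xa_x$. For extremal marginals with equal flux, \eqref{eqFlux} gives $j_{\pm\infty}=0$. Then all $a_x$ vanish.
\end{proof}

\begin{cor}\label{corLocal}
If $\mu\in\Ie$ has densities $(\rho_-,\rho_+)$, then $\tau_x\mu\to\nu_{\rho_\pm}$ as $x\to\pm\infty$.
\end{cor}
\begin{proof}
Let $\mu'$ be the limit of $\tau_x\mu$ along a sequence $x\to+\infty$. For $c\in(0,1)$, take an invariant coupling of $\mu$ with the homogeneous process of law $\nu_c$. Along a further subsequence its shifts converge to an ordered invariant coupling of $\mu'$ and $\nu_c$ for the homogeneous dynamics. A blocking configuration is not comparable with a $\nu_c$-typical one. So Theorem~\ref{thmLiggett} gives $\mu'=\int\nu_a\,m(da)$.

We compute $j_{+\infty}$ in two ways, from \eqref{eqjBern} and from \eqref{eqFlux}:
\begin{equation}
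\int(f(a)-f(c))\Id_{a>c}\,m(da)=(f(\rho_+)-f(c))\Id_{\rho_+>c},\qquad0<c<1.
\end{equation}
The two sides are the integrals over $(c,1)$ of $f'(u)\,m((u,1])$ and of $f'(u)\Id_{u<\rho_+}$. Hence $m$ is the point mass at $\rho_+$. The case $x\to-\infty$ follows by (P4).
\end{proof}

\subsection{Escape of second class particles}
\begin{prop}\label{propEscape}
Let $\eta\leq\xi$ be a stationary pair of perturbed solutions whose laws are extremal and have the same flux. If $0<\rho_+(\xi)<1/2$, then $\eta=\xi$.
\end{prop}
\begin{proof}
Suppose that site $z$ is a discrepancy at time $0$ with positive probability. On this event, let $Y(t)$ be the position of that discrepancy, where discrepancies keep their order. Let $h$ and $h'$ be the height functions of $\xi$ and $\eta$, normalized to agree at $(z,0)$. Then
\begin{equation}\label{eqY}
Y(t)\geq x\quad\Longleftrightarrow\quad h(x,t)\geq h'(x,t).
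\end{equation}
We show that $Y(t)\to\infty$ with positive probability, and then that this is impossible.

\emph{Step 1: far from the defect, the discrepancy keeps moving.} Let $\alpha=1-2\rho_+(\xi)\in(0,1)$ and $\delta=\alpha/(8V)$. Put
\begin{equation}
t_l=(1+\delta)^l,\qquad n_l=t_{l+1}-t_l=\delta t_l,\qquad y_l=\lfloor\alpha t_l/4\rfloor,
\end{equation}
and define the events
\begin{equation}
E_l=\big\{h(y_{l+1},t_{l+1})=h_{(-\infty,y_l],t_l}(y_{l+1},t_{l+1})\big\}.
\end{equation}
For large $l$ we have $y_{l+1}\leq y_l+\alpha n_l/2$ and $y_l-Vn_l>b$. By (P2), outside a negligible event, the two heights in $E_l$ do not change if the dynamics after time $t_l$ is replaced by the homogeneous one. By Proposition~\ref{propShape}, almost surely for all large $l$, the profile $h(y_l+\cdot,t_l)$ satisfies \eqref{eqLocHyp} with $n=n_l$. We apply Lemma~\ref{lemLoc} conditionally on the past at time $t_l$. By Borel--Cantelli, almost surely $E_l$ occurs for all large $l$.

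If $Y(t_l)\geq y_l$, then $h\geq h'$ on $(-\infty,y_l]$ at time $t_l$. By (P1), $h_{(-\infty,y_l],t_l}\geq h'$ at all later times. So \eqref{eqY} gives
\begin{equation}\label{eqInduct}
E_l\cap\{Y(t_l)\geq y_l\}\subseteq\{Y(t_{l+1})\geq y_{l+1}\}.
\end{equation}

\emph{Step 2: the discrepancy can get far from the defect.} Let $Z(t)$ be the position of the particle of $\xi$ that starts at $z$, where the particles of $\xi$ keep their order. Then $Z(t)\geq x$ if and only if $h(x,t)-x\geq h(z,0)-z$. By \eqref{eqShape}, almost surely
\begin{equation}
\frac{h(y_l,t_l)-y_l}{t_l}\to\frac{1-\alpha^2}{2}-\frac{\alpha(1-\alpha)}{4}>0.
\end{equation}
Hence there is a deterministic $l_0$ such that the event
\begin{equation}
A=\{\eta_0(z)<\xi_0(z)\}\cap\{Z(t_{l_0})\geq y_{l_0}\}\cap\bigcap_{l\geq l_0}E_l
\end{equation}
has positive probability. This event is determined by $\eta_0$, the trajectory of $\xi$ on $[0,t_{l_0}]$ and the marks after time $t_{l_0}$.

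Let $B$ be the event that, during $[0,t_{l_0}]$, no mark falls on a bond joining $Z(t)$ to another particle of $\xi$. Such marks are passive for $\xi$. By (P3), $\Pb(B\,|\,A)\geq e^{-Ct_{l_0}}>0$. On $A\cap B$ the discrepancy moves together with the tagged particle, so $Y(t_{l_0})=Z(t_{l_0})\geq y_{l_0}$. By \eqref{eqInduct}, $Y(t_l)\geq y_l$ for all $l\geq l_0$. By (P2) and Borel--Cantelli, $Y(t)\geq y_l-Vn_l$ on $[t_l,t_{l+1}]$ for all large $l$. Thus $Y(t)\to\infty$ almost surely on $A\cap B$.

\emph{Step 3: recurrence.} Let $N(t)$ be the net number of discrepancies which cross bond $z+1$ to the right during $(0,t]$. It is the difference of the currents of $\xi$ and $\eta$. The two fluxes are equal, so $N(t)/t\to0$ almost surely. The sequence $(N(m))_{m\in\N}$ has stationary, integrable, integer-valued increments. Such a sequence with $N(m)/m\to0$ visits $0$ infinitely often almost surely~\cite[Theorem~6.3.2]{Du19}. But on $A\cap B$ we have $N(t)\geq1$ for all large $t$, a contradiction.
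\end{proof}

\begin{cor}\label{corUnique}
Let $\mu,\mu'\in\Ie$ have the same flux $\phi\in(0,1/4)$. If both have right density less than $1/2$, or both have left density greater than $1/2$, then $\mu=\mu'$.
\end{cor}
\begin{proof}
Take an extremal invariant coupling. It is ordered by Lemma~\ref{lemFlux}, and the direction of the order is deterministic by ergodicity. Proposition~\ref{propEscape} gives the first case. The second follows by (P4).
\end{proof}

\subsection{Absence of stationary shocks}
If the density on the left is less than $1/2$, the characteristics there move towards the defect. The next proposition recovers the incoming process, as it would have evolved without the defect.

\begin{prop}\label{propWave}
Let $h$ be the stationary solution for some $\mu\in\Ie$ with $0<\rho_-<1/2$. For $T\in\R$, let $k^T$ be the \emph{homogeneous} solution started at time $-T$ from $\min_{y\leq0}\{h(y,-T)+|x-y|\}$. Then the limit
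\begin{equation}
h^-(x,t)=\lim_{T\to\infty,\ T\in\N}k^T(x,t)
\end{equation}
exists almost surely and is a homogeneous solution. For each $t$, almost surely $h^-(x,t)=h(x,t)$ for all sufficiently negative $x$. The joint law of $\eta$, $h^--h$ and the marks is invariant under time shifts.
\end{prop}
\begin{proof}
Let $\alpha=1-2\rho_-$. Fix $u\in[0,1)$, and let $T<T'$ be consecutive elements of $\N\cup(\N+u)$, so that $T'-T\leq1$. Put $y_*=-\lceil\sqrt T\rceil$. By (P2), outside an event which is negligible in $T$, the two profiles $k^T(\cdot,-T)$ and $k^{T'}(\cdot,-T)$ coincide with $h(\cdot,-T)$ on $(-\infty,y_*]$ and have slope $1$ on $[|y_*|,\infty)$. Each of them then satisfies
\begin{equation}
k(y,-T)-k(y_*,-T)\geq(y-y_*)-4|y_*|,\qquad y\geq y_*.
\end{equation}
Together with \eqref{eqShape}, this shows that almost surely, for all large $T$, both profiles satisfy \eqref{eqLocHyp} with $n=T$ and with the origin moved to $y_*$. They also have the same truncation \eqref{eqTrunc} to $I=(-\infty,y_*]$.

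We apply Lemma~\ref{lemLoc} to both, conditionally on the past at time $-T$. By Borel--Cantelli there is an almost surely finite $T_0$ such that, for all consecutive $T<T'$ with $T\geq T_0$,
\begin{equation}
k^T(x,0)=k^{T'}(x,0)\quad\text{for all }x\leq\alpha T/4.
\end{equation}
So $k^T(x,0)$ is eventually constant for every $x$, and on $x\leq0$ the limit equals $k^{T_0}(x,0)$. By (P2), almost surely each $k^T(\cdot,0)$ agrees with $h(\cdot,0)$ far enough to the left. Hence so does the limit.

The same argument applies at any other fixed time. A solution depends locally on its initial data, so the limit is a homogeneous solution. Its value at time $s$ is determined by the past up to time $s$. Finally, the limits along $\N$ and along $\N+u$ coincide almost surely for each $u$. The construction therefore commutes with time shifts, which proves stationarity.
\end{proof}

\begin{prop}\label{propNoShock}
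No $\mu\in\Ie$ has densities $(\rho,1-\rho)$ with $0<\rho<1/2$.
\end{prop}
\begin{proof}
Suppose that there is one. Proposition~\ref{propWave} and its reflection give homogeneous solutions $h^-$ and $h^+$ which agree with $h$ far to the left and far to the right, respectively. The triple
\begin{equation}\label{eqTriple}
\big(\eta^-_t,\ \eta^+_t,\ h^-(\cdot,t)-h^+(\cdot,t)\big)
\end{equation}
is stationary in $t$. The law of $\eta^-_t$ is invariant for the homogeneous dynamics and has left density $\rho$. By Theorem~\ref{thmLiggett} it is $\nu_\rho$. Likewise $\eta^+_t$ has law $\nu_{1-\rho}$. These two measures have the same flux, so $\eta^-_t\leq\eta^+_t$ by Lemma~\ref{lemFlux}. Consequently $h^--h^+$ increases from $-\infty$ to $+\infty$ in steps of size $2$, and it vanishes somewhere.

Let $\zeta$ be the homogeneous solution started at time $0$ from $\min\{h^-,h^+\}$. Let $M_t$ be the smallest $M\geq0$ such that $\zeta_t=\eta^-_t$ on $(-\infty,-M)$ and $\zeta_t=\eta^+_t$ on $(M,\infty)$. We apply Theorem~\ref{thmCross} conditionally on the past at time $0$. It shows that $M_t\leq M$ as soon as
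\begin{equation}
(h^+-h^-)(-M,t)\geq2G_t\quad\text{and}\quad(h^--h^+)(M,t)\geq2G_t.
\end{equation}
The variables $G_t$ are tight and \eqref{eqTriple} is stationary. Hence $(M_t)_{t\geq0}$ is tight.

Take a Ces\`aro limit of the law of $(\eta^-_t,\zeta_t,\eta^+_t)$. For each $M$, the set of triples with the two agreement properties above is closed. So under the limit the middle configuration almost surely agrees with a $\nu_\rho$-distributed configuration far to the left, and with a $\nu_{1-\rho}$-distributed one far to the right. Its law is invariant for the homogeneous dynamics and has densities $(\rho,1-\rho)$. This contradicts Theorem~\ref{thmLiggett}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmMain}}
Part (a) follows from \eqref{eqJ}, Proposition~\ref{propShape} and Corollary~\ref{corLocal}.

\emph{Step 1: zero flux.} Let $\mu\in\Ie$ have flux $0$. Lemma~\ref{lemFlux}, applied to extremal couplings, shows that for each $n$ either $\mu\leq\pi_n$ or $\mu\geq\pi_n$ stochastically. By \eqref{eqBlock}, $\pi_n\to\nu_0$ as $n\to\infty$ and $\pi_n\to\nu_1$ as $n\to-\infty$. So if $\mu\leq\pi_n$ for all $n$, then $\mu=\nu_0$, and if $\mu\geq\pi_n$ for all $n$, then $\mu=\nu_1$. In the remaining case $\pi_m\leq\mu\leq\pi_n$ for some $m,n$. Then $\mu$ is concentrated on $\bigcup_l\Omega_l$, and by extremality it is one of the $\pi_l$. Thus the elements of $\Ie$ with zero flux are $\mu_0=\nu_0$, $\mu_1=\nu_1$ and the $\pi_n$.

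\emph{Step 2: constraints on Ces\`aro limits.} Let $\eta$ be a perturbed solution and $\zeta$ a homogeneous solution with law $\nu_c$, both started at time $0$. Suppose that $\eta_0\leq\zeta_0$ on $x\geq0$. For $x>b$, no positive discrepancy of $(\eta,\zeta)$ starts or is created at a site $y\geq x$. So the net number of them which have crossed bond $x$ to the right is nonnegative at all times. Therefore $j_x\geq0$ under every Ces\`aro limit of the pair. By \eqref{eqFlux}, every Ces\`aro limit of $\eta$ satisfies the first of the following inequalities. The other two are obtained in the same way on the left, with the roles of $\eta$ and $\zeta$ exchanged for the last one:
\begin{align}
\E\big[(f(\rho_+)-f(c))\Id_{\rho_+>c}\big]&\geq0&&\text{if }\eta_0\leq\zeta_0\text{ on }x\geq0,\label{eqB1}\\
\E\big[(f(\rho_-)-f(c))\Id_{\rho_->c}\big]&\leq0&&\text{if }\eta_0\leq\zeta_0\text{ on }x<0,\label{eqB2}\\
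\E\big[(f(c)-f(\rho_-))\Id_{\rho_-<c}\big]&\leq0&&\text{if }\eta_0\geq\zeta_0\text{ on }x<0.\label{eqB3}
\end{align}

\emph{Step 3: maximal flux.} Any Ces\`aro limit from the step initial condition has flux $J$. By \eqref{eqJ}, almost all of its extremal components have flux $J$. Hence $0\leq J\leq1/4$ by Proposition~\ref{propShape}. Inequalities \eqref{eqB1} and \eqref{eqB3} with $c=1/2$ give $\rho_+\leq1/2\leq\rho_-$ almost surely. So there is $\mu_*\in\Ie$ with flux $J$ and densities $(1-\lambda,\lambda)$. By Step~1 the densities $(1,0)$ do not occur, and so $J>0$.

Suppose that $J<1/4$, and let $\mu\in\Ie$ have flux $J$. By Proposition~\ref{propNoShock}, either its right density is $\lambda$ or its left density is $1-\lambda$. In both cases $\mu=\mu_*$ by Corollary~\ref{corUnique}. In particular, $\mu_*$ is the only Ces\`aro limit from the step initial condition.

\emph{Step 4: intermediate flux.} Let $\mu\in\Ie$ have flux $f(\rho)$ with $0<\rho<\lambda$. Its densities are not $(\rho,1-\rho)$, by Proposition~\ref{propNoShock}. Suppose that they are $(1-\rho,\rho)$. For an invariant coupling of $\mu$ and $\mu_*$, formula \eqref{eqFlux} gives $j_{-\infty}=f(\rho)-J<0$ and $j_{+\infty}=0$. This contradicts $j_{-\infty}\geq j_{+\infty}$. So the densities are $(\rho,\rho)$ or $(1-\rho,1-\rho)$. By Corollary~\ref{corUnique}, at most one element of $\Ie$ has either of these pairs of densities.

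\emph{Step 5: existence.} By (P4) it remains to consider a Ces\`aro limit from $\nu_\rho$ with $0<\rho\leq1/2$. Since $\nu_\rho\leq\nu_{1/2}$, inequality \eqref{eqB1} with $c=1/2$ gives $\rho_+\leq1/2$ almost surely. By the previous steps, almost every extremal component then either has densities $(a,a)$ with $a<\lambda$, or has flux $J$ and densities $(1-\lambda,\lambda)$. In particular,
\begin{equation}
\rho_-\in[0,\lambda)\cup\{1-\lambda\}\quad\text{almost surely}.
\end{equation}
Now take $c=\rho$ and $\zeta_0=\eta_0$. Since $f$ is strictly increasing on $[0,1/2]$, inequality \eqref{eqB3} gives $\rho_-\geq\rho$ almost surely.

If $\rho\geq\lambda$ and $J<1/4$, it follows that $\rho_-=1-\lambda$, and the Ces\`aro limit is $\mu_*$. If $\rho<\lambda$, then $f(\rho_-)>f(\rho)$ whenever $\rho_->\rho$. So \eqref{eqB2} gives $\rho_-=\rho$ almost surely. Thus an element $\mu_\rho\in\Ie$ with densities $(\rho,\rho)$ exists, and by Step~4 the Ces\`aro limit equals it. This completes the proof of (b) and (c).\qed

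\subsection{Proof of Corollary~\ref{corMain}}
We have seen that $J$ is the largest flux of an invariant measure. Hence $J\leq\min_xp_x$, which settles (ii).

For (i) we use Theorem~2 of~\cite{BSS14}. It states that in TASEP with one slow bond of rate $r<1$ and step initial condition, the time $T_n$ needed for $n$ particles to cross that bond satisfies $\lim_{n\to\infty}\E T_n/n>4$. By the subadditive ergodic theorem, this is equivalent to $J<1/4$. In TASEP, deleting marks can only lower the height function. So further slow bonds cannot increase $J$.

Every invariant measure is a mixture of the measures in \eqref{eqList}. By Theorem~\ref{thmMain}(a), its limit at $-\infty$ is a mixture of the $\nu_a$ with $a\notin[\lambda,1-\lambda)$, and therefore differs from $\nu_\lambda$. The statement at $+\infty$ follows by (P4). Finally, the measures of~\cite{BSS17} are the weak limits of the process started from $\nu_\rho$ and from the step initial condition. They thus coincide with the Ces\`aro limits $\mu_\rho$ and $\mu_*$.\qed

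\appendix
\section{A uniform hydrodynamic bound}\label{AppHydro}
Our only input here is the law of large numbers for the step initial condition, see~\cite{Ro81} for $q=0$ and~\cite{BF87} in general. If $k^{\rm step}$ is the homogeneous solution started from $|x|$, then for every $z\in\R$,
\begin{equation}\label{eqLLN}
n^{-1}k^{\rm step}(\lfloor zn\rfloor,n)\to g(z,1)\quad\text{in probability}.
\end{equation}

\begin{prop}\label{propHydro}
For all $\e>0$ and $m\geq1$ there is a constant $C$ such that, for every homogeneous solution $k$ with deterministic initial data, every $x\in\Z$ and every real $n\geq1$,
\begin{equation}
\Pb\big(|k(x,n)-\mathcal T_nk(x)|>\e n\big)\leq Cn^{-m}.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: $k=k^{\rm step}$.} Divide $[0,n]$ into $\lceil n\rceil$ intervals of length at most $1$. Let $k^{(i)}$ be the solution obtained by resampling the marks in the $i$-th interval, and let $N_y$ be the total number of old and new marks on bond $y$ in that interval. Up to time $n$, both solutions equal $|y|$ for $|y|>R$. Here $R$ is determined by the rightmost particles and the leftmost holes, and is bounded by a sum of four Poisson variables with mean at most $pn$. At the end of the $i$-th interval the two solutions differ by at most $2\max_{|y|\leq R}N_y$. By (P1) the same bound holds at time $n$. By the Cauchy--Schwarz inequality,
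\begin{equation}
\E\max_{|y|\leq R}N_y^m\leq C_m\sum_{y\in\Z}\Pb(R\geq|y|)^{1/2}\leq C'_mn.
\end{equation}
So the martingale obtained by revealing the intervals one after the other has increments of $L^m$-norm $O(n^{1/m})$. For $m\geq4$, Burkholder's inequality gives, uniformly in $x$,
\begin{equation}\label{eqConc}
\|k(x,n)-\E k(x,n)\|_m\leq C_mn^{3/4}.
\end{equation}
Together with \eqref{eqLLN}, this gives $\E k(x,n)=g(x,n)+o(n)$ for $x=\lfloor zn\rfloor$. The error is uniform in $x$, because both functions are $1$-Lipschitz and $k(x,n)-|x|$ is nonnegative and nonincreasing in $|x|$. Since $\mathcal T_nk^{\rm step}=g(\cdot,n)$, Markov's inequality and \eqref{eqConc} prove the claim in this case.

\emph{Step 2: general initial data.} For each $y$, the solution $k_{\{y\}}$ is a translated step solution, and $k\leq k_{\{y\}}$. Taking $y$ to be a minimizer in $\mathcal T_nk(x)$, we get the upper bound from Step~1.

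For the lower bound, let $I$ be the interval of radius $\lceil Vn\rceil$ around $x$. By (P2), $k(x,n)=k_I(x,n)$ outside a negligible event. Cut $I$ into intervals $I_1,\ldots,I_K$ of length at most $\e n/8$, where consecutive intervals share an endpoint and $K$ is bounded in terms of $\e$. Applying Theorem~\ref{thmCross} $K-1$ times gives, outside a negligible event,
\begin{equation}
k_I(x,n)\geq\min_{1\leq i\leq K}k_{I_i}(x,n)-\e n/4.
\end{equation}
Pick $y_i\in I_i$. The inequality $k_{I_i}\geq k_{\{y_i\}}-\e n/4$ holds at time $0$, and hence at time $n$ by (P1). By Step~1, outside a negligible event,
\begin{equation}
k_{\{y_i\}}(x,n)\geq k(y_i,0)+g(x-y_i,n)-\e n/2\geq\mathcal T_nk(x)-\e n/2
\end{equation}
for all $i$. Combining these bounds completes the proof.
\end{proof}

\end{document}
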